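\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Mf}{\mathfrak{M}}
\newcommand{\Nf}{\mathfrak{N}}
\newcommand{\Lf}{\mathfrak{L}}
\newcommand{\Kf}{\mathfrak{K}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\tA}{\tilde{A}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\si}{\mathsf{i}}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
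\newtheorem{lem}[thm]{Lemma}

\title[Simple characters for quantum affinizations]{The characters of simple modules for quantum toroidal algebras and general quantum affinizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the characters of the simple highest weight modules over the quantum affinization of an arbitrary symmetrizable Kac--Moody algebra, for generic $q$ and at roots of unity, by an explicit recursion of Kazhdan--Lusztig type. Hernandez defined $q,t$-characters and Kazhdan--Lusztig polynomials for a class of non finite Cartan matrices and left open their meaning in representation theory. For generic $q$ we prove that they give the simple characters, in particular for the non simply laced quantum toroidal algebras. We also prove that they give the Jordan blocks of the Cartan subalgebra, and that his algorithm is well defined in types $A_1^{(1)}$ and $A_2^{(2)}$, as he conjectured. At roots of unity we show that his polynomials do not give the simple characters, already in type $A_2^{(1)}$. The proofs use the decomposition theorem for moduli spaces of representations of a quiver without relations.
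\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Drinfeld's presentation of a quantum affine algebra by currents makes sense for every symmetrizable generalized Cartan matrix $C$. The resulting algebra is called a quantum affinization. For $C$ affine it is a quantum toroidal algebra \cite{GKV}. Its simple highest weight modules $L(\psi)$ with finite dimensional weight spaces are labelled by tuples $\psi$ of rational functions, and the integrable ones by dominant monomials $m$ in variables $Y_{i,a}$ \cite{H3}. The basic problem is to compute their $q$-characters, in the sense of Frenkel and Reshetikhin \cite{FR}.

Nakajima solved this problem in types $ADE$ \cite{N1,N3}. He deformed the products of fundamental $q$-characters into elements $E_t(m)$ of a quantum torus and defined bar invariant elements $L_t(m)$ by
$$E_t(m)=L_t(m)+\sum_{m'<m}P_{m',m}(t)L_t(m'),\qquad P_{m',m}(t)\in t^{-1}\ZZ[t^{-1}].$$
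He then proved that $L_t(m)$ specializes to $\chi_q(L(m))$. His tool, the theory of quiver varieties, requires $C$ to be symmetric.

Hernandez \cite{H1} constructed $L_t(m)$ algebraically in all finite types and conjectured the same result. This was proved in type $B$ by Fujita, Hernandez, Oh and Oya \cite{FHOO}, and in all classical types by Fujita and Qin \cite{FQ}. For all finite types, the preprint \cite{Sh} reduces it to a conjecture on a filtration of standard modules, and Varagnolo and Vasserot \cite{VV2} express simple characters through canonical bases.

In \cite{H2} Hernandez extended his construction to roots of unity, and to generalized Cartan matrices with $C_{ij}C_{ji}\leq 3$ for $i\neq j$. For non finite $C$ the link with representations was left open. There the coproduct, the dual modules and the lowest weights of the finite theory are missing. To our knowledge, no Kazhdan--Lusztig type algorithm has been established for non finite $C$ when $C$ is not symmetric or when $q$ is a root of unity.

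We prove the following results.

\begin{enumerate}
\item For every symmetrizable $C$ and every $q$ with $q_i^2\neq1$ for all $i$, the characters of all the modules $L(\psi)$ are given by an explicit recursion on Laurent polynomials (theorem \ref{algo}). At roots of unity we work with the algebra generated by the Drinfeld generators, without divided powers.
\item For generic $q$, the element $L_t(m)$ of \cite{H2} specializes to $\chi_q(L(m))$ for all the Cartan matrices considered there (theorem \ref{kl}). The theorem also covers the types $A_1^{(1)}$ and $A_2^{(2)}$, where the existence of $q,t$-characters was conjectured in \cite[\S4.3.2]{H2}, and toroidal algebras with two generic parameters as in \cite[\S7.2]{H2}. The finite types are a special case.
\item At roots of unity the corresponding statement is false in type $A_2^{(1)}$ (proposition \ref{counter}). So the algorithm of \cite{H2} cannot replace the recursion in (1).
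\item In the situation of (2), the coefficients of $L_t(m)$ give the Jordan blocks of the Cartan subalgebra on $L(m)$ (theorem \ref{jordan}). Such an interpretation was proposed by Nakajima \cite{N2}; see \cite{Ze} for simply laced standard modules.
\end{enumerate}

Let us describe the method. The zeros of the structure functions of the algebra define a quiver $\Gamma$, which in finite type is the quiver of Hernandez and Leclerc \cite{HL}. We impose \emph{no relations} on it. The moduli space $\Mf$ of stable framed representations is then smooth, and it is projective over a cone $\Mf_0$. The contravariant form of a highest weight module turns out to be the intersection form of the central fiber. Hence the weight spaces of $L(\psi)$ are the multiplicity spaces of the skyscraper sheaf at the vertex of the cone. Unlike Nakajima's graded quiver varieties for generic $q$, the cone has many strata that come from oriented cycles of $\Gamma$. The main point is that these strata never contribute a skyscraper sheaf under the operations that we use.

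Several ingredients are borrowed. The residue formula for the contravariant form is due to Negu\c{t} \cite{Ne}, and \cite{Sh} defines $q,t$-characters by shuffle algebras. The use of intersection forms follows \cite{CG,N1}, and the use of a torus action for products follows \cite{VV1}. Our triangularity statement is modelled on Qin's triangular bases \cite{Q}. The recursion in (1) relies on the integrality theorem of Meinhardt--Reineke and Davison--Meinhardt \cite{MR,DM}.

Section \ref{back} fixes the setting, and section \ref{torus} recalls the $t$-deformed algebra and the polynomials of \cite{H2}. Section \ref{geom} identifies the weight spaces geometrically. Section \ref{formulas} gives restriction and product formulas. The generic case is treated in section \ref{generic}, and the general case, including roots of unity, in section \ref{roots}. Section \ref{appl} contains applications. A list of notations closes the paper.

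\section{Background}\label{back}

\subsection{Cartan matrices and structure functions}

Let $C=(C_{ij})_{i,j\in I}$ be a generalized Cartan matrix, and let $r_i$ be positive integers with $r_iC_{ij}=r_jC_{ji}$. Put $l_{ij}=\mathrm{lcm}(r_i,r_j)$, and join $i\neq j$ by $-r_iC_{ij}/l_{ij}$ edges. For an oriented edge $e:i\to j$ we write $l_e=l_{ij}$, and $\bar e$ is the opposite oriented edge. Let $\Omega$ be a choice of one orientation for each edge.

We fix $q\in\CC^*$ such that $q_i=q^{r_i}$ satisfies $q_i^2\neq1$ for all $i$. We also fix parameters $d_e\in\CC^*$ with $d_{\bar e}=d_e^{-1}$ (for similar parameters see \cite{N1,KP}). Set
$$\zeta_{ii}(z,z')=\frac{q_i^2z-z'}{z-z'},\qquad
\zeta_{ij}(z,z')=\prod_{\substack{e\in\Omega\\ e:i\to j}}(q^{-l_e}d_ez-z')\prod_{\substack{e\in\Omega\\ e:j\to i}}(d_ez'-q^{-l_e}z)\quad(i\neq j),$$
and $\rho_{ij}(z,z')=\zeta_{ji}(z',z)/\zeta_{ij}(z,z')$.

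Suppose that the $c$ edges between $i$ and $j$ have the parameters $q^{l_{ij}(c+1-2k)}$, $1\leq k\leq c$. Then the product telescopes and $\rho_{ij}=(z-q^{b}z')/(q^{b}z-z')$ with $b=r_iC_{ij}$. This is Drinfeld's structure function.

\subsection{Highest weight modules}\label{hw}

We consider $\NN^I$-graded vector spaces with operators $x^\mp_{i,k}$ ($k\in\ZZ$) of degree $\pm\alpha_i$, where $(\alpha_i)$ is the basis of $\NN^I$. They also carry Laurent series $\phi_i^\pm(z)=\sum_k\phi^\pm_{i,k}z^{-k}$ in $z^{\mp1}$, with commuting coefficients of degree $0$. With $x_j^\pm(z)=\sum_kx^\pm_{j,k}z^{-k}$, we require
\begin{align*}
\phi_i^\epsilon(z)x_j^\pm(z')&=\rho_{ij}(z,z')^{\mp1}x_j^\pm(z')\phi_i^\epsilon(z)\qquad(\epsilon=\pm),\\
[x^+_{i,k},x^-_{j,l}]&=\delta_{ij}\,\frac{\phi^+_{i,k+l}-\phi^-_{i,k+l}}{q_i-q_i^{-1}}.
\end{align*}
These relations hold in the quantum affinization with trivial central charge, and in its shifted versions.

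An \emph{$\ell$-weight} is a tuple $\psi=(\psi_i)$ of nonzero rational functions. A highest weight vector of $\ell$-weight $\psi$ is a vector of degree $0$ on which $\phi_i^+(z)$ and $\phi_i^-(z)$ act by the expansions of $\psi_i$ at $\infty$ and at $0$.

The universal module generated by such a vector is the sum, over all words $(i_1,\dots,i_n)$ in $I$, of the spaces $\CC[z_1^{\pm1},\dots,z_n^{\pm1}]$. The operator $x^-_{i,p}$ appends the letter $i$ and multiplies by $z_{n+1}^p$. The other operators are determined by the relations:
\begin{align}
\phi_i^\pm(z)P&=\psi_i(z)\prod_k\rho_{ii_k}(z,z_k)\,P,\label{cartan}\\
x^+_{i,p}P&=\frac1{q_i-q_i^{-1}}\sum_{k:\,i_k=i}\int_{z_k}z_k^p\,\psi_i(z_k)\prod_{l<k}\rho_{ii_l}(z_k,z_l)\,P.\label{raise}
\end{align}
Here $\int_z$ is the constant term of the expansion at $z=\infty$ minus the constant term of the expansion at $z=0$, and the letter $i_k$ is deleted in the $k$-th term.

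Let $L(\psi)$ be the simple graded quotient. A homogeneous vector vanishes in $L(\psi)$ if and only if it is killed by all products of operators $x^+$ that bring it to degree $0$. The quantum affinization also has quadratic and Serre relations. We do not need them, because any of its simple graded modules of highest $\ell$-weight $\psi$ is isomorphic to $L(\psi)$.

For $x=(i,a)\in I\times\CC^*$, let $\Psi_x$ and $Y_{i,a}$ be the $\ell$-weights whose $i$-th components are
$$z-a\qquad\text{and}\qquad q_i\,\frac{z-aq_i^{-1}}{z-aq_i}$$
respectively, the other components being $1$. Let $A_{j,b}^{-1}=(\rho_{ij}(z,b))_{i\in I}$. Then
\begin{equation}\label{root}
A_{j,b}^{-1}=Y_{j,bq_j^{-1}}^{-1}Y_{j,bq_j}^{-1}\prod_{e:i\to j}\ \prod_{k=1}^{l_e/r_i}Y_{i,\,bd_e^{-1}q^{l_e}q_i^{1-2k}},
\end{equation}
where $e$ runs over all the oriented edges ending at $j$.

\subsection{The quiver}

Let $\Gamma$ be the quiver with set of vertices $\Gamma_0=I\times\CC^*$ and arrows
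$$\varepsilon:(i,a)\to(i,aq_i^2),\qquad e:(i,a)\to(j,aq^{-l_e}d_e)\quad\text{for each oriented edge }e:i\to j.$$
It has no loops. Let $n_{xy}$ be the number of arrows from $x$ to $y$. For $x=(i,a)$ and $y=(j,b)$ we have
\begin{equation}\label{local}
\zeta_{ij}(ae^{\xi},be^{\xi'})\in(\xi-\xi')^{n_{xy}-\delta_{xy}}\,\CC[[\xi,\xi']]^\times.
\end{equation}

Vectors indexed by $\Gamma_0$ always have finite support. We write $\mathbf e_x$ for the basis vectors and $\la\,,\ra$ for the standard pairing. We put $|v|=\sum_xv_x$ and $|v|_i=\sum_av_{i,a}$. Define a skew-symmetric operator $B$ by
$$(Bv)_x=\sum_y(n_{yx}-n_{xy})v_y.$$
Let $g(\psi)_{i,a}$ be the order of vanishing of $\psi_i$ at $a$. With $A^{-v}=\prod_xA_x^{-v_x}$, formula (\ref{local}) gives $g(A^{-v})=Bv$.

\section{The $t$-deformed algebra}\label{torus}

\subsection{Monomials, product and involution}

A \emph{monomial} is a symbol $M=\psi\tA^{-v}$, where $\psi$ is an $\ell$-weight and $v\geq0$. Its $\ell$-weight is $\psi A^{-v}$, and we put $g(M)=g(\psi)+Bv$. The commutative product of monomials is written by juxtaposition. The deformed product is $M*M'=t^{\Lambda(M,M')}MM'$, where
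$$\Lambda(\psi\tA^{-v},\psi'\tA^{-v'})=\la g(\psi),v'\ra-\la g(\psi'),v\ra+\la Bv,v'\ra.$$
We allow series $\sum_vc_v(t)M\tA^{-v}$ with finitely many terms for each value of $|v|$. The bar involution fixes the monomials and inverts $t$.

The exponents $\alpha,\beta$ of \cite[\S3.1.2]{H2} are the values of $2\Lambda$ on the generators. So this is the product of \cite{H2}, for generic $q$ and at roots of unity, written in the bar invariant basis. When the matrix $B(z)$ of \cite{H2} is not symmetric, it is the product of \cite[\S7.3.4]{H2}.

\subsection{Reminder: Kazhdan--Lusztig polynomials in the generic case}\label{reminder}

\begin{defi}
Condition (R) holds if there is a group homomorphism $\hgt:\CC^*\to\RR$ with $\hgt(q)=1$ and $|\hgt(d_e)|<r_i+r_j-l_e$ for all $e:i\to j$.
\end{defi}

We call $\hgt(a)$ the height of $Y_{i,a}$. Condition (R) says that in (\ref{root}) the heights of the variables with positive exponent lie strictly between $\hgt(b)-r_j$ and $\hgt(b)+r_j$. This is the right-negativity used by Frenkel and Mukhin \cite{FM}. It forces $q$ to be generic, that is, not a root of unity. For generic $q$ it holds in the following cases.

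\begin{itemize}
\item All $d_e$ are $1$, and $\min(|C_{ij}|,|C_{ji}|)\leq1$ for $i\neq j$. This includes the matrices with $C_{ij}C_{ji}\leq3$, and $A_2^{(2)}$.
\item $C$ is of type $A_1^{(1)}$, $r_1=r_2=2$, and the two edges have parameters $q^{\pm1}$. This is the deformation chosen in \cite{H2}.
\item $C$ is of type $A_n^{(1)}$, $r_i=1$, and $d_e=d$ along the cycle, with $q$ and $d$ multiplicatively independent.
\end{itemize}

Assume (R) until the end of this section, and consider monomials $M=\psi\tA^{-v}$ with $\psi$ a product of variables $Y_{i,a}$. The $\ell$-weight of $M$ is written uniquely as $\prod Y_{i,a}^{u_{i,a}(M)}$. We say that $M$ is \emph{$i$-dominant} if $u_{i,a}(M)\geq0$ for all $a$, and \emph{dominant} if this holds for all $i$. To \emph{transport} a series $\sum c_vM'\tA^{-v}$ to $M$ means to replace it by $\sum c_vM\tA^{-v}$.

For $M$ $i$-dominant, multiply the elements $(Y_{i,a}+Y_{i,a}\tA_{i,aq_i}^{-1})^{*u_{i,a}(M)}$ in order of increasing height, and transport the result to $M$. Call it $E_{i,t}(M)$. The completed span $\Kf_{i,t}$ of these elements is the completed kernel of the $i$-th deformed screening operator \cite[\S4.1]{H2}. Put $\Kf_t=\bigcap_i\Kf_{i,t}$.

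In a nonzero series of $\Kf_t$, the terms with minimal $|v|$ are dominant. So for $M$ dominant there is at most one series $F_t(M)=M+\sum_{v\neq0}c_vM\tA^{-v}$ in $\Kf_t$ with no other dominant monomial. The deformed algorithm of \cite{H1,H2} is the recursion for its coefficients, and it is well defined exactly when $F_t(M)$ exists.

Suppose that the $F_t(Y_{i,a})$ exist. For $M$ dominant, multiply the $F_t(Y_{i,a})^{*u_{i,a}(M)}$ in order of increasing height, and transport the result to $M$. Call it $E_t(M)$. Hernandez's series $L_t(M)=M+\cdots$ are defined by \cite[\S6.1]{H2}
\begin{equation}\label{kldef}
\overline{L_t(M)}=L_t(M),\qquad E_t(M)=L_t(M)+\sum_{v\neq0}P_{M,v}(t)L_t(M\tA^{-v}),
\end{equation}
where the $M\tA^{-v}$ are dominant and $P_{M,v}\in t^{-1}\ZZ[t^{-1}]$. There is at most one solution. This follows by induction on $|v|$, because no nonzero element of $t^{-1}\ZZ[t^{-1}]$ is bar invariant.

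\section{Simple modules and quiver moduli}\label{geom}

In this section and the next, $C$, $q$ and the $d_e$ are arbitrary. Sheaves have complex coefficients.

\subsection{Moduli spaces}

Let $V,W^+,W^-$ be $\Gamma_0$-graded spaces of dimensions $v,w^+,w^-$. Put $w=(w^+,w^-)$ and $g=w^+-w^-$. A \emph{framed representation} is a representation of $\Gamma$ on $V$ together with graded maps $\si:W^+\to V$ and $\sj:V\to W^-$. It is the same as a representation of dimension $(1,v)$ of the quiver obtained by adding a vertex $\infty$, with $w_x^+$ arrows $\infty\to x$ and $w^-_x$ arrows $x\to\infty$. It is \emph{stable} if $\ker\sj$ contains no nonzero subrepresentation of $V$.

Let $\Mf=\Mf(v,w)$ be the quotient of the stable locus by $GL_v=\prod GL(V_x)$, and let $\Mf_0=\Mf_0(v,w)$ be the affine quotient of the whole space. By \cite{K}, $\Mf$ is smooth and $\pi:\Mf\to\Mf_0$ is projective. The coordinate ring of $\Mf_0$ is generated by the traces of cycles and the entries of the maps $\sj p\si$, for $p$ a path \cite{LP}. Scaling all the maps contracts $\Mf_0$ to a point $0$. The fiber $\Lf=\pi^{-1}(0)$ consists of the stable points with $V$ nilpotent and $\si=0$.

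For a complex $K$ on such a cone, let $[K:\delta]=\sum_km_kt^k$, where $m_k$ is the multiplicity of $\CC_0[-k]$ as a direct summand of $K$. The complex $\pi_*\IC_\Mf$ is semisimple and self-dual \cite{BBD}. Let $H(v,w)$ be the graded multiplicity space of $\CC_0$ in it. Its Poincar\'e polynomial $[\pi_*\IC_\Mf:\delta]$ is bar invariant.

The intersection form of $\Mf$ on $H_*(\Lf)$ is the natural map from the costalk to the stalk of $\pi_*\IC_\Mf$ at $0$. For a simple perverse sheaf other than $\CC_0$, the costalk lies in positive degrees and the stalk in negative degrees. Hence, as in \cite[\S8.5]{CG},
\begin{equation}\label{rad}
H(v,w)=H_*(\Lf)/(\text{radical of the intersection form}),
\end{equation}
with $H_k(\Lf)$ placed in degree $\dim\Mf-k$.

\subsection{The intersection form}

Let $\bx=(x_1,\dots,x_n)$ be a word in $\Gamma_0$ of content $v$. Let $\Fl_\bx$ be the variety of points of $\Lf$ with a flag of subrepresentations $V_1\subset\dots\subset V_n=V$ such that $V_k/V_{k-1}$ is the one dimensional representation $S_{x_k}$. Put $\xi_k=c_1((V_k/V_{k-1})^*)$ and
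$$D_\bx=\prod_{l<k}(\xi_k-\xi_l)^{n_{x_kx_l}-\delta_{x_kx_l}}.$$
We write $\Res$ for the coefficient of $(\xi_1\cdots\xi_n)^{-1}$ in the expansion for $|\xi_1|\ll\dots\ll|\xi_n|$.

\begin{lem}\label{flags}
The variety $\Fl_\bx$ is a tower of projective bundles, possibly empty, and
$$\int_{\Fl_\bx}P=\Res\ \frac{P}{D_\bx\prod_k\xi_k^{w^-_{x_k}}}\qquad(P\in\CC[[\xi_1,\dots,\xi_n]]).$$
The images of the classes $P\cap[\Fl_\bx]$ span $H_*(\Lf)$.
\end{lem}

\begin{proof}
Put $x=x_k$. By stability the map
$$(V_{k-1})_x\longrightarrow W^-_x\oplus\bigoplus_{x\to y}(V_{k-1})_y$$
is injective. The stable extensions $V_k$ of $S_x$ by $V_{k-1}$ correspond to the lines in its cokernel. This gives the tower. The integral follows from the push-forward formula for a projective bundle, applied for $k=n,\dots,1$.

The contraction gives $H^k(\Mf)\simeq H^k(\Lf)$. Since $\Mf$ is smooth and $\Lf$ is projective, this group is pure of weight $k$. The map $\coprod_\bx\Fl_\bx\to\Lf$ is surjective with smooth projective source, so it is injective on pure cohomology \cite[8.2.5]{De}. Thus it is surjective on homology.
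\end{proof}

Let $\by$ be a second word of content $v$ and $Q$ a power series. Put
$$R_\by(Q)=\Sym\Big(Q\prod_{k<l}(\xi_k-\xi_l)^{n_{y_ky_l}-\delta_{y_ky_l}}\Big),$$
where we sum over the permutations that preserve $\by$. This is a power series, symmetric in the $v_x$ variables attached to each vertex $x$. So it can be evaluated on the variables of $\bx$. Define a pairing on $\mathcal P_v=\bigoplus_\bx\CC[[\xi_1,\dots,\xi_n]]$ by
\begin{equation}\label{pairing}
(P,Q)_g=\Res\ \frac{P\,R_\by(Q)\prod_k\xi_k^{g_{x_k}}}{D_\bx},
\end{equation}
for $P$ in the summand $\bx$ and $Q$ in the summand $\by$.

\begin{prop}\label{form}
The space $H(v,w)$ is the quotient of $\mathcal P_v$ by the left kernel of $(\,,)_g$. As a graded space it depends only on $v$ and on the restriction of $g$ to the support of $v$.
\end{prop}

\begin{proof}
Fix a flag of type $\by$ in $V$. The framed representations that preserve it and have $\si=0$ form a linear subspace, and $\Fl_\by$ is the quotient of its stable part by a Borel subgroup. Up to sign, the Euler class of the normal space of this subspace is
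$$\prod_{k<l}(\xi_k-\xi_l)^{n_{y_ky_l}}\prod_k\xi_k^{w^+_{y_k}}.$$
Pushing forward along the flag variety of $GL_v$ divides by the product of the positive roots and symmetrizes. So the class in $H^*(\Mf)$ dual to the image of $Q\cap[\Fl_\by]$ is $\pm R_\by(Q)\prod_k\xi_k^{w^+_{y_k}}$.

By lemma \ref{flags}, its value on $P\cap[\Fl_\bx]$ is $\pm(P,Q)_g$, with a sign independent of $\bx$. The first claim now follows from (\ref{rad}). A homogeneous $P$ has degree $2\deg P+\dim\Mf-2\dim\Fl_\bx$. This depends on $w$ only through $\la w^++w^-,v\ra-2\la w^-,v\ra=\la g,v\ra$.
\end{proof}

\begin{defi}
We write $H(g,v)$ for $H(v,w)$, and $h_{g,v}(t)\in\NN[t^{\pm1}]$ for its Poincar\'e polynomial. For a monomial $M$ we put
$$G_t(M)=\sum_vh_{g(M),v}(t)\,M\tA^{-v}.$$
\end{defi}

For given $w$ and $n$, only finitely many $\Fl_\bx$ are nonempty. So $G_t(M)$ is a series in the sense of section \ref{torus}. It is bar invariant, with leading term $M$.

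\subsection{The contravariant form}

\begin{thm}\label{weights}
For every $\ell$-weight $\psi$ we have $L(\psi)\simeq\bigoplus_vH(g(\psi),v)$. On the summand $v$, the series $\phi_i^\pm(z)$ act by the class $\psi_i(z)\prod_k\rho_{ii_k}(z,a_ke^{\xi_k})$, where $x_k=(i_k,a_k)$. Their generalized eigenvalue is thus $\psi A^{-v}$, and $G_t(\psi)$ specializes at $t=1$ to the $q$-character of $L(\psi)$.
\end{thm}

\begin{proof}
We first derive the residue formula of \cite{Ne} in our setting. Let $P$ lie in the summand $(i_1,\dots,i_n)$ of the universal module, and let $(j_1,\dots,j_n)$ be a rearrangement of this word. To $Q=\prod z_k^{p_k}$ we attach the scalar $x^+_{j_1,p_1}\cdots x^+_{j_n,p_n}P$, and we extend linearly in $Q$. By (\ref{raise}) it equals, up to a nonzero constant,
$$\sum_\sigma\int\!\cdots\!\int P\cdot Q(z_{\sigma(1)},\dots,z_{\sigma(n)})\prod_k\psi_{i_k}(z_k)\prod_{\substack{l<k\\ \sigma^{-1}(l)<\sigma^{-1}(k)}}\rho_{i_ki_l}(z_k,z_l),$$
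where $\sigma$ runs over the permutations with $i_{\sigma(k)}=j_k$ for all $k$. The last product is
\begin{equation}\label{ratio}
\prod_{k<l}\zeta_{j_kj_l}(z_{\sigma(k)},z_{\sigma(l)})\Big/\prod_{l<k}\zeta_{i_ki_l}(z_k,z_l).
\end{equation}

In each factor $\rho$, the variable sent to $0$ or $\infty$ is the one with the larger index. So all the terms can be computed on the same contours: $z_k$ runs over the boundary of the annulus $T_k^{-1}<|z_k|<T_k$, with $1\ll T_1\ll\dots\ll T_n$ and measure $dz_k/2\pi\sqrt{-1}z_k$. We integrate in $z_1$, then in $z_2$, and so on. The result is a finite sum of iterated residues at points $(a_1,\dots,a_n)$. Such a point defines a word $\bx$ by $x_k=(i_k,a_k)$.

Each residue depends only on a finite jet of $P$ at this point, and on finite jets of $Q$ at the permuted points. The latter define words $\by$ with the same content as $\bx$. By the Chinese remainder theorem all these jets can be chosen independently. So the pairing is a direct sum, over $v$, of pairings on $\mathcal P_v$.

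Put $z_k=a_ke^{\xi_k}$. Then $\psi_{i_k}(z_k)$ is a unit times $\xi_k^{g(\psi)_{x_k}}$, and (\ref{local}) applies to (\ref{ratio}). The units coming from $\psi$ and from the denominator depend only on $\bx$, and we absorb them in $P$. The units coming from the numerator depend only on $\by$, and we absorb them in $Q$. What remains is (\ref{pairing}), so proposition \ref{form} gives the isomorphism. Multiplication by units commutes with (\ref{cartan}), which gives the action of $\phi_i^\pm(z)$.
\end{proof}

\section{Restriction and product formulas}\label{formulas}

\subsection{Decomposition along the strata}

Let $J\subset\Gamma_0$. Let $\Mf^J(v,w)$ be King's moduli space \cite{K} for a stability parameter that vanishes on $J$ and is positive on the other vertices of $\Gamma$. A framed representation is semistable for it when all the subrepresentations contained in $\ker\sj$ are supported on $J$. The map $\pi$ factors into projective maps
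$$\Mf\xrightarrow{\ \pi^J\ }\Mf^J\longrightarrow\Mf_0,$$
and $\Mf^J=\Mf_0$ for $J=\Gamma_0$.

A point of $\Mf^J$ is a direct sum $V'\oplus U$. Here $V'$ is framed and stable for this parameter, and $U$ is a semisimple representation of $\Gamma$ supported on $J$. Let $\mathcal S_u\subset\Mf^J(u,w)$ be the smooth open set of the $V'$ of dimension $u$. It is irreducible or empty.

Let $\Nf(v'')$ be the affine variety of semisimple representations of $\Gamma$ of dimension $v''$. For $v''$ supported on $J$, the direct sum defines a map
$$\varsigma:\Mf^J(u,w)\times\Nf(v'')\to\Mf^J(u+v'',w).$$
It is finite. For $J=\Gamma_0$ this is because it is a map of cones with $\varsigma^{-1}(0)=\{0\}$. In general it has finite fibers, and it is proper because it lies over this map of cones. We regard $\mathcal S_u$ as a subvariety of $\Mf^J(u+v'',w)$ through $\mathcal S_u\times\{0\}$.

We call a complex \emph{negligible} if it is a direct sum of complexes $\varsigma_*(K\boxtimes K'')$, where $K''$ is a simple perverse sheaf on some $\Nf(v'')$ with support of positive dimension. All the perverse composition factors of such a complex have supports of positive dimension. So $[\,\cdot:\delta]$ vanishes on the negligible complexes on $\Mf_0$.

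\begin{lem}\label{slice}
Up to a negligible direct summand,
$$\pi^J_*\IC_{\Mf(v,w)}\simeq\bigoplus_u\IC(\mathcal S_u)\otimes H(g+Bu,v-u).$$
The sum is over the $u\leq v$ with $v-u$ supported on $J$, and $\IC(\emptyset)=0$.
\end{lem}

\begin{proof}
We stratify $\Mf^J$ by the dimension vectors and multiplicities of the stable summands. Let $X=V'\oplus U$ be a point, and let $G_X$ be its stabilizer. Luna's slice at $X$ is the $G_X$-module $\Ext^1(X,X)$, computed in the quiver with the vertex $\infty$ \cite{Lu,LP}. Luna's \'etale maps are cartesian over the quotients. So they identify $\pi^J$, locally near $X$, with the map from the quotient of $\Ext^1(X,X)$ for the restricted determinant character to its affine quotient.

The $G_X$-fixed part of $\Ext^1(X,X)$ is the tangent space of the stratum, and it splits off as a factor. So $\pi^J$ is locally trivial along the strata. By the decomposition theorem, $\pi^J_*\IC_\Mf$ is a sum of shifted intersection complexes of simple local systems on strata.

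The map $\varsigma$ identifies a stratum with a product $\mathcal S_u\times\mathcal S''$, where $\mathcal S''$ is a stratum of $\Nf(v-u)$. A simple local system on it is an external product. If $\mathcal S''\neq\{0\}$, then $\dim\mathcal S''>0$ because $\mathcal S''$ is stable under scaling. The corresponding summands are therefore negligible.

If $\mathcal S''=\{0\}$, then $U$ is a sum of representations $S_x$ with $x\in J$, and $G_X=GL_{v-u}$. The transversal part of the slice is the space of framed representations of dimension $(v-u,w')$, where
\begin{align*}
w'^+_x&=\dim\Ext^1(V',S_x)=w^+_x+\sum_yn_{yx}u_y-u_x,\\
w'^-_x&=\dim\Ext^1(S_x,V')=w^-_x+\sum_yn_{xy}u_y-u_x.
\end{align*}
We have used the Euler form, and the fact that there are no morphisms between $V'$ and $S_x$ in either direction. Thus $w'^+-w'^-=g+Bu$ on $J$. So the multiplicity local system on $\mathcal S_u$ has the fiber $H(g+Bu,v-u)$.

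It remains to see that this local system is constant. A point of $\Mf$ over $V'\in\mathcal S_u$ has no unframed subrepresentation. So it contains $V'$, with nilpotent quotient. The flags that begin with $V'$ and have steps $S_x$ form towers of projective bundles over $\mathcal S_u$, as in lemma \ref{flags}. The fibers of $\pi^J$ have pure cohomology, being central fibers of the local model. So the monomials in the $\xi_k$ on these towers span the homology of every fiber, and they do so by global flat sections. Hence the cohomology sheaves of $\pi^J_*\IC_\Mf$ are constant on $\mathcal S_u$, and so are their direct summands.
\end{proof}

\subsection{Restriction}

Let $G^J_t(M)$ be the sum of the terms of $G_t(M)$ with $v$ supported on $J$.

\begin{prop}\label{restr}
We have $G_t(M)=\sum_ub_u(t)\,G_t^J(M\tA^{-u})$ with $b_u\in\NN[t^{\pm1}]$.
\end{prop}

\begin{proof}
We push lemma \ref{slice} forward to $\Mf_0$ and apply $[\,\cdot:\delta]$. The push-forward commutes with $\varsigma_*$. So negligible complexes stay negligible, and the multiplicity $b_u$ obtained from $\IC(\mathcal S_u)$ does not depend on $v$.
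\end{proof}

\subsection{Product}

\begin{thm}\label{prod}
For all monomials $M_1,M_2$ we have
$$G_t(M_1)*G_t(M_2)=t^{\Lambda(M_1,M_2)}\sum_uN_u(t)\,G_t(M_1M_2\tA^{-u}),$$
with $N_0=1$ and $N_u\in\NN[t^{\pm1}]$. Let $u\neq0$.
\begin{enumerate}
\item If $g(M_1)\leq0$ on the support of $u$, then $N_u\in t^{-1}\NN[t^{-1}]$.
\item If both $g(M_1)\leq0$ and $g(M_2)\leq0$ on the support of $u$, then $N_u=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $g_k=g(M_k)=w_k^+-w_k^-$ with disjoint supports, and put $W^\pm=W_1^\pm\oplus W_2^\pm$. Let $\CC^*$ act with weight $0$ on $W_1^\pm$ and weight $1$ on $W_2^\pm$.

At a fixed point of $\Mf(v,w)$ the space $V$ is graded. By stability only the weights $0$ and $1$ occur. So the fixed components are the $Z=\Mf(v_1,w_1)\times\Mf(v_2,w_2)$ with $v_1+v_2=v$. The normal directions of weight $1$ have rank
$$\nu_{12}=\sum_{x,y}n_{xy}v_{1,x}v_{2,y}+\la w_1^+,v_2\ra+\la w_2^-,v_1\ra-\la v_1,v_2\ra.$$
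Those of weight $-1$ have the rank $\nu_{21}$ obtained by exchanging $1$ and $2$. Hence
\begin{equation}\label{shift}
\nu_{12}-\nu_{21}=\la g_1,v_2\ra-\la g_2,v_1\ra+\la Bv_1,v_2\ra.
\end{equation}

Let $\iota$ be the inclusion in $\Mf_0$ of the closed set of points that have a limit at $0\in\CC$. Let $\kappa$ be the limit map, with values in $\Mf_0$, and put $\mathcal R=\kappa_!\iota^*$. The preimage of this closed set in $\Mf$ is filtered by the attracting cells, which are affine bundles of rank $\nu_{12}$ over the components $Z$. So $\mathcal R\pi_*\IC_\Mf$ is an iterated extension of the complexes $(\pi|_Z)_*\IC_Z[\nu_{21}-\nu_{12}]$. With their natural Tate twists these are pure of the same weight, so the extension splits \cite{BBD}.

The map $\pi|_Z$ is $\pi\times\pi$ followed by the direct sum map. The latter is finite, and only the origin maps to the origin. Therefore
$$[\mathcal R\pi_*\IC_\Mf:\delta]=\sum_{v_1+v_2=v}t^{\nu_{12}-\nu_{21}}h_{g_1,v_1}h_{g_2,v_2}.$$

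We now compute the same polynomial by lemma \ref{slice}, with $J=\Gamma_0$. The map $\varsigma$ is finite and equivariant, and $\CC^*$ acts trivially on $\Nf$. So $\mathcal R\varsigma_*(K\boxtimes K'')=\varsigma_*(\mathcal RK\boxtimes K'')$. Hence negligible complexes stay negligible, and $N_u=[\mathcal R\IC(\mathcal S_u):\delta]$ does not depend on $v$. We get
$$[\mathcal R\pi_*\IC_\Mf:\delta]=\sum_uN_u\,h_{g_1+g_2+Bu,v-u}.$$
Together with (\ref{shift}) this is the product formula. Clearly $N_0=1$.

In case (1), $w_1^+$ vanishes on the support of $u$. So the maps $\sj p\si$ on $\Mf_0(u,w)$ have no entry of weight $1$, and $\mathcal R$ is the restriction to the fixed locus. A summand $\CC_0[-k]$ of $\mathcal R\IC(\mathcal S_u)$ then contributes in degree $k$ to the stalk of $\IC(\mathcal S_u)$ at $0$. As $0\notin\mathcal S_u$, this forces $k<0$.

In case (2) we have $\si=0$. So no framed representation of dimension $u$ is simple, and $\mathcal S_u$ is empty.
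\end{proof}

\section{The generic case}\label{generic}

In this section we assume (R).

\begin{thm}\label{kl}
For every dominant monomial $M$ the series $F_t(M)$ exists. The equations (\ref{kldef}) have the solution $L_t(M)=G_t(M)$, with $P_{M,v}\in t^{-1}\NN[t^{-1}]$. In particular, for $m=\prod Y_{i,a}^{u_{i,a}}$ dominant, $L_t(m)$ specializes at $t=1$ to $\chi_q(L(m))$, and
$$\prod_{i,a}\chi_q(L(Y_{i,a}))^{u_{i,a}}=\chi_q(L(m))+\sum_{v\neq0}P_{m,v}(1)\,\chi_q(L(mA^{-v})).$$
\end{thm}

\subsection{Bounds on the support}

Put $\tau(j,b)=\hgt(b)-r_j$.

\begin{lem}\label{bounds}
Let $m=\prod Y_{i,a}^{u_{i,a}}$ be dominant, and suppose that $h_{g(m),v}\neq0$. Then
$$|v|_i\leq\sum_au_{i,a}+\sum_{j\neq i}|C_{ij}|\,|v|_j\qquad(i\in I).$$
Moreover $\tau\geq\min\{\hgt(a):u_{i,a}>0\text{ for some }i\}$ on the support of $v$.
\end{lem}

\begin{proof}
Take $W^+_{i,aq_i^{-1}}=W^-_{i,aq_i}=\CC^{u_{i,a}}$, so that $g=g(m)$. Consider the following function on $\Mf_0$, a framed version of the potential of \cite{HL}:
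$$f=\mathrm{tr}(\sj\varepsilon\si)+\sum_{\substack{e\in\Omega\\ e:i\to j}}\Big(\mathrm{tr}(\bar e\,e\,\varepsilon^{l_e/r_i})-\mathrm{tr}(\bar e\,\varepsilon^{l_e/r_j}e)\Big).$$
The complex $\pi_*\IC_\Mf$ has a skyscraper summand at $0$. So its vanishing cycles for $f$ have a nonzero stalk at $0$. Vanishing cycles commute with proper direct images, hence $f\circ\pi$ has a critical point on $\Lf$. At this point
$$\sj\varepsilon=0,\qquad e\,\varepsilon^{l_e/r_i}=\varepsilon^{l_e/r_j}e\quad\text{for every oriented edge }e:i\to j.$$

By stability, $V^*$ is spanned by the components of the maps $\sj p$, for $p$ a path. We use the relations to move powers of $\varepsilon$ to the left. It then suffices to take for $p$ a product of blocks $e\varepsilon^k$, with $e:i\to j$ and $0\leq k<l_e/r_i$.

So the part of $V^*$ of colour $i$ is spanned by components of $\sj$ and by the forms $\lambda e\varepsilon^k$, where $\lambda$ runs over a basis of the part of colour $j$. Since $\sum_{e:i\to j}l_e/r_i=|C_{ij}|$, this gives the first inequality.

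Along a block, the function $\tau$ changes by
$$2kr_i-l_e+\hgt(d_e)+r_i-r_j\leq l_e-r_i-r_j+\hgt(d_e)<0.$$
The path $p$ ends at a vertex $(i,aq_i)$ with $u_{i,a}>0$, where $\tau=\hgt(a)$. This gives the second claim.
\end{proof}

Write $G^i_t$ for $G_t^J$ with $J=\{i\}\times\CC^*$. By theorem \ref{weights} in rank one, $G^i_t(M)$ at $t=1$ gives the character of a simple highest weight module over $U_{q_i}(L\mathfrak{sl}_2)$. The classification of finite dimensional modules \cite{CP} shows that
\begin{equation}\label{cp}
\text{if }G^i_t(M)\text{ has finitely many terms, then }M\text{ is }i\text{-dominant.}
\end{equation}

\subsection{Triangularity}

\begin{prop}\label{triang}
Let $m=Y_1\cdots Y_k$ be a product of variables $Y_{i,a}$, listed by weakly increasing height. Then
$$G_t(Y_1)*\cdots*G_t(Y_k)=G_t(m)+\sum_{v\neq0}P_v(t)\,G_t(m\tA^{-v}),$$
where $P_v\in t^{-1}\NN[t^{-1}]$ and only dominant monomials $m\tA^{-v}$ occur.
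\end{prop}

\begin{proof}
By theorem \ref{prod} there is such an expansion with $P_v\in\NN[t^{\pm1}]$. There are no cancellations. So if $P_v\neq0$, all the monomials of $G_t(m\tA^{-v})$ occur in the product. The monomials of the product satisfy both conclusions of lemma \ref{bounds}, as we see by applying it to each factor. The first conclusion shows that $G^i_t(m\tA^{-v})$ is finite for all $i$. By (\ref{cp}), $m\tA^{-v}$ is dominant.

Let $Y_1=Y_{i,a}$ and $J=\{x:\tau(x)\geq\hgt(a)\}$. By the second conclusion, all the vectors $v$ that occur are supported on $J$. The only positive entry of $g(Y_1)$ is at $(i,aq_i^{-1})$, which is not in $J$. So $g(Y_1)\leq0$ on $J$.

We expand $G_t(Y_2)*\cdots*G_t(Y_k)$ by induction on $k$ and multiply on the left by $G_t(Y_1)$. The term $G_t(Y_2\cdots Y_k\tA^{-v})$ gives
$$t^{\la g(Y_1),v\ra}\sum_uN_u\,G_t(m\tA^{-v-u}),$$
where $v$ and $u$ are supported on $J$. We have $\la g(Y_1),v\ra\leq0$. For $u\neq0$ we have $N_u\in t^{-1}\NN[t^{-1}]$, by theorem \ref{prod}(1). The claim follows.
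\end{proof}

\subsection{Proof of theorem \ref{kl}}

In rank one, lemma \ref{bounds} gives $|v|\leq1$ for the terms of $G_t(Y_{i,a})$. So $G^i_t(Y_{i,a})=Y_{i,a}+Y_{i,a}\tA^{-1}_{i,aq_i}$. By proposition \ref{triang} in rank one, the $E_{i,t}(M)$ are unitriangular combinations of the $G^i_t(M')$ with $M'$ $i$-dominant. Inverting, we get $G_t^i(M')\in\Kf_{i,t}$ for every $i$-dominant $M'$.

Let $M$ be dominant. By proposition \ref{restr}, $G_t(M)$ is a combination of series $G^i_t(M')$ with coefficients in $\NN[t^{\pm1}]$. These series are finite by lemma \ref{bounds}, so the $M'$ are $i$-dominant by (\ref{cp}). Hence $G_t(M)\in\Kf_t$. We remove the other dominant monomials $M'$ of $G_t(M)$, degree by degree, by subtracting multiples of $G_t(M')$. This constructs $F_t(M)$.

Next we show that $F_t(Y_{i,a})=G_t(Y_{i,a})$. As in \cite{FM}, call a nontrivial monomial in the $Y_{j,b}^{\pm1}$ right-negative if its variables of maximal height all have negative exponents. This property is preserved by products. By (R) it holds for all the $A_x^{-1}$ and for $Y_{i,a}A_{i,aq_i}^{-1}$.

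With $w^-=\mathbf e_{i,aq_i}$, every word $\bx$ of positive length with $\Fl_\bx\neq\emptyset$ begins with $(i,aq_i)$. So all the monomials of $G_t(Y_{i,a})$ except the first are right-negative, hence not dominant. This proves the equality.

Proposition \ref{triang}, transported to $M$, now says that the bar invariant series $G_t(M)$ solve (\ref{kldef}). The statements at $t=1$ follow from theorem \ref{weights}.\qed

\section{Roots of unity and arbitrary Cartan matrices}\label{roots}

We drop condition (R). The polynomial $h_{g,v}$ involves only the support of $v$. So we fix a finite set $J\subset\Gamma_0$, take all dimension vectors in $\NN^J$, and truncate all series accordingly. We put $[k]=(t^k-t^{-k})/(t-t^{-1})$ and $\Psi^g=\prod_x\Psi_x^{g_x}$.

\subsection{The algorithm}

Choose $\theta\in\RR^J$ with coordinates linearly independent over $\QQ$. Two nonzero dimension vectors have the same slope $\la\theta,v\ra/|v|$ only if they are proportional. Let
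$$\EE_0(y)=\prod_{k\geq0}(1+t^{-1-2k}y).$$
Given Laurent polynomials $\omega_v=\sum_k\omega_{v,k}t^k\in\ZZ[t^{\pm1}]$ for $v\neq0$, we form the product, in order of increasing slope,
\begin{equation}\label{dilog}
\EE=\prod_{v\neq0}^{\longrightarrow}\ \prod_{k\in\ZZ}\EE_0\big((-t)^k\tA^{-v}\big)^{(-1)^k\omega_{v,k}}.
\end{equation}
It is a series in the $\tA^{-v}$ with coefficients in $\QQ(t)$.

\begin{thm}\label{algo}
There are unique bar invariant Laurent polynomials $\omega_v$ and $h_{g,v}$, for $g\in\ZZ^J$, with the following three properties.
\begin{enumerate}
\item For $g\leq0$,
$$\sum_vh_{g,v}\,\Psi^g\tA^{-v}=\EE*\Psi^g*\EE^{-1}.$$
\item For $x\in J$ there are polynomials $c_{x,u}$, with $c_{x,\mathbf e_x}=1$ and $c_{x,u}\in t^{-1}\ZZ[t^{-1}]$ for $u\neq\mathbf e_x$, such that for all $v\geq\mathbf e_x$,
$$t^{1-v_x}h_{-\mathbf e_x,v}=\sum_{\mathbf e_x\leq u\leq v}c_{x,u}\,h_{Bu,v-u}.$$
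\item Write $g=g^+-g^-$ with $g^\pm\geq0$ of disjoint supports. There are polynomials $N_{g,u}$, with $N_{g,0}=1$ and $N_{g,u}\in t^{-1}\ZZ[t^{-1}]$ for $u\neq0$, such that for all $v$,
$$t^{-\la g^+,v\ra}h_{-g^-,v}=\sum_{u\leq v}N_{g,u}\,h_{g+Bu,v-u}.$$
\end{enumerate}
Each of these polynomials is computed in finitely many steps. The $h_{g,v}$ are the polynomials of section \ref{geom}. Hence for every $\ell$-weight $\psi$ the character of $L(\psi)$ is
$$\sum_vh_{g(\psi),v}(1)\,\psi A^{-v},$$
where the term $v$ lies in degree $\sum_i|v|_i\alpha_i$.
\end{thm}

The only input of this recursion is the skew-symmetric matrix $B$.

\subsection{Uniqueness}

Property (3) together with (1) gives $h_{g,0}=1$. Suppose that all the polynomials indexed by dimension vectors $u$ with $|u|<|v|$ are known. Choose $x$ with $v_x\geq1$.

The coefficient of $\tA^{-v}$ in $\EE$ is $\omega_v/(t-t^{-1})$ plus known terms. So (1) gives
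$$h_{-\mathbf e_x,v}=[v_x]\,\omega_v+(\text{known terms}).$$
On the right side of (2), all the terms are known except $c_{x,v}$, which is known modulo $t^{-1}\ZZ[t^{-1}]$. Hence we know
$$t^{1-v_x}[v_x]\,\omega_v=(1+t^{-2}+\dots+t^{2-2v_x})\,\omega_v$$
modulo $t^{-1}\ZZ[t^{-1}]$. This determines the coefficients of $\omega_v$ in degrees $\geq0$, and bar invariance gives the others.

Now (1) gives $h_{g,v}$ for all $g\leq0$, and (2) gives $c_{y,v}$ for all $y$. For general $g$, (3) gives $h_{g,v}+N_{g,v}$. The first term is bar invariant and the second lies in $t^{-1}\ZZ[t^{-1}]$, so both are determined. Each step uses finitely many earlier polynomials.

\subsection{Existence}

We check that the polynomials $h_{g,v}$ of section \ref{geom} have the three properties. The character formula then follows from theorem \ref{weights}.

\subsubsection{Property (3)}
If $w^-=0$, there is no stable point for $v\neq0$. So $G_t(\Psi^{g^+})=\Psi^{g^+}$. Property (3) is theorem \ref{prod}(1) for $M_1=\Psi^{-g^-}$ and $M_2=\Psi^{g^+}$.

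\subsubsection{Property (2)}
Let $\Mf=\Mf(v,w)$ with $w^+=0$ and $w^-=\mathbf e_x$, so that $\Mf_0=\Nf(v)$. At a stable point the form $\sj:V_x\to\CC$ is nonzero. Let $\Mf'\to\Mf$ be the bundle of vectors $s\in V_x$ with $\sj(s)=1$. It is an affine bundle of rank $v_x-1$.

Write $V=\ker\sj\oplus\CC s$, and regard $\CC s$ as the space at the vertex $\infty$. Since $\Gamma$ has no loops, we get a framed representation on $\ker\sj$, with $w'^+_y=n_{xy}$ and $w'^-_y=n_{yx}$. The two stability conditions agree. So $\Mf'=\Mf(v-\mathbf e_x,w')$, and $w'^+-w'^-=B\mathbf e_x$.

Let $\pi':\Mf'\to\Mf_0'$ be the map to the affine quotient. Forgetting the decomposition of $V_x$ gives a map of cones $\varphi:\Mf_0'\to\Nf(v)$, and
$$\varphi_*\pi'_*\IC_{\Mf'}=\pi_*\IC_\Mf[v_x-1].$$
Applying $[\,\cdot:\delta]$ to the right side gives $t^{1-v_x}h_{-\mathbf e_x,v}$.

For the left side we use lemma \ref{slice}, with the set of all vertices. The map $\varphi$ commutes with $\varsigma$, so $\varphi_*$ preserves negligible complexes. We obtain the formula in (2), with
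$$c_{x,u}=[\varphi_*\IC(\mathcal S_{u-\mathbf e_x}):\delta].$$
This does not depend on $v$, and $c_{x,\mathbf e_x}=1$.

For a complex equivariant under the contracting action on a cone, the stalk at $0$ equals the global cohomology. So $\varphi_*K$ and $K$ have the same stalk at $0$ for equivariant $K$. For $K=\IC(\mathcal S_{u-\mathbf e_x})$ with $u\neq\mathbf e_x$, this stalk lies in negative degrees. Hence $c_{x,u}\in t^{-1}\NN[t^{-1}]$.

\subsubsection{Property (1)}
Let $\mathcal X_v$ be the stack of representations of $\Gamma$ of dimension $v$, with its map $p:\mathcal X_v\to\Nf(v)$. Let $\mathcal H_v$ be the total perverse cohomology of $p_!\IC_{\mathcal X_v}$, and put
$$\EE'=\sum_v[\mathcal H_v:\delta]\,\tA^{-v}.$$
Its coefficients lie in $\ZZ((t^{-1}))$.

For $w^+=0$ and $w^-=-g'$, the variety $\Mf(v,w)$ is open in a vector bundle of rank $-\la g',v\ra$ over $\mathcal X_v$. The codimension of the complement tends to infinity when all the $g'_x$ tend to $-\infty$. So $[\mathcal H_v:\delta]$ is the limit of $t^{\la g',v\ra}h_{g',v}$. In other words,
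$$\EE'=\lim_{g'\to-\infty}G_t(\Psi^{g'})*\Psi^{-g'}.$$
For $g,g'\leq0$, theorem \ref{prod}(2) gives $G_t(\Psi^g)*G_t(\Psi^{g'})=G_t(\Psi^{g+g'})$. In the limit we get
$$G_t(\Psi^g)*\EE'=\EE'*\Psi^g.$$

It remains to show that $\EE'$ has the form (\ref{dilog}). We use the integrality and wall-crossing theorems \cite[Theorems A and B]{DM} for the zero potential; see also \cite{MR}. Let $\mathcal B_v$ be the intersection complex of the moduli space of slope semistable representations of dimension $v$ if there is a stable one, and $0$ otherwise. Let $\bar{\mathcal B}_v$ be its direct image under the projective map to $\Nf(v)$.

The theorems say that $\bigoplus_v\mathcal H_v$ is the ordered product, over the slopes $\mu$, of the objects
$$\Sym\Big(\bigoplus_{v\text{ of slope }\mu}\ \bigoplus_{k\geq0}\bar{\mathcal B}_v[1+2k]\Big).$$
Products and symmetric powers are formed by direct image under the direct sum maps. The symmetric powers follow the Koszul sign rule. The product is shifted by the skew-symmetrized Euler form, as in the definition of $*$. Replacing $\theta$ by $-\theta$ reverses the order of the factors, so we can assume that it is the order in (\ref{dilog}).

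The direct sum maps are finite. So a summand of $\bar{\mathcal B}_v$ with support of positive dimension contributes no skyscraper sheaf to a product or to a symmetric power. Put $\omega_v=[\bar{\mathcal B}_v:\delta]$. It is bar invariant because $\bar{\mathcal B}_v$ is self-dual. A summand $\CC_0[-k]$ of $\bar{\mathcal B}_v$ contributes an exterior algebra if $k$ is even, and a symmetric algebra if $k$ is odd. In both cases its series is $\EE_0((-t)^k\tA^{-v})^{(-1)^k}$. So $\EE'=\EE$, and theorem \ref{algo} is proved.\qed

\subsection{Comparison with the polynomials of \cite{H2}}

For $q$ of finite order $s$ and $C$ not finite, bar invariant series $\hat L^s_t(m)$ are defined in \cite[\S6.2.4]{H2} by the equations (\ref{kldef}). The standard series there is $\tau_{s,t}(E_t(m))$. To compute $\tau_{s,t}$, one writes a generic monomial as a $*$-product of generators in decreasing order of the exponent of $q$, and takes the same product at the root of unity \cite[\S5.2.1]{H2}.

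\begin{prop}\label{counter}
Let $C$ be of type $A_2^{(1)}$, with $r_i=1$ and $d_e=1$. Let $q$ have order $3$, and let $m=Y_{1,q^0}^2$. Then $\hat L^3_t(m)$ does not specialize to the character of $L(m)$.
\end{prop}

\begin{proof}
Put $x_k=(k,q^k)$ for $k=1,2,3$, and $v=\mathbf e_{x_1}+\mathbf e_{x_2}+\mathbf e_{x_3}$. On these vertices $g(m)=-2\mathbf e_{x_1}$.

For generic $q$, the arrows between them are $x_3\to x_2\to x_1$. Then $\Mf=\mathbb P^1$ and $\Mf_0$ is a point. So the coefficient of $m\tA^{-v}$ in $E_t(m)$ is $[2]$, by theorem \ref{prod}(2). The other terms of $E_t(m)$ that contain each colour once are supported on $\{x_1,(2,q^2),(3,q^2)\}$ or on $\{x_1,(2,q^3),(3,q^2)\}$. They stay distinct from $v$ when $q^3=1$.

When $q^3=1$ there is one more arrow, $x_1\to x_3$. Now $\pi$ is the projection $\mathbb P^1\times\CC\to\CC$, so $h_{g(m),v}=0$.

The new arrow lowers $\Lambda(\tA_{x_3}^{-1},\tA_{x_1}^{-1})$ by $1$. The other exponents in $\tA_{x_3}^{-1}*\tA_{x_2}^{-1}*\tA_{x_1}^{-1}*m$ do not change. So the coefficient of $m\tA^{-v}$ in $\tau_{3,t}(E_t(m))$ is $t^{-1}[2]=1+t^{-2}$. By (\ref{root}) we have $A^{-v}=1$, and $mA^{-u}$ is not dominant for $0\neq u\leq v$, $u\neq v$. Hence $m\tA^{-v}$ has the coefficient $1$ in $\hat L^3_t(m)$.

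In degree $\alpha_1+\alpha_2+\alpha_3$, only two vectors contain $x_1$ and give the $\ell$-weight $m$. They are $v$ and its image under the exchange of the colours $2$ and $3$. So in this degree the $\ell$-weight $m$ has multiplicity $2$ in $\hat L^3_t(m)$ and multiplicity $0$ in $L(m)$.
\end{proof}

Each simple root occurs only once in this degree, so the discrepancy is not caused by the absence of divided powers.

\section{Applications}\label{appl}

In this section we assume (R) again.

\subsection{The deformed algorithm and positivity}

\begin{cor}
The deformed algorithm is well defined, in particular in type $A_2^{(2)}$ and in type $A_1^{(1)}$ with $r_1=r_2=2$. It stops if and only if the classical algorithm stops. The coefficients of the $L_t(M)$, and their structure constants for the product $*$, lie in $\NN[t^{\pm1}]$.
\end{cor}

The first two statements were conjectured in \cite[\S4.3.2 and \S7.1.2]{H2}.

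\begin{proof}
The first statement and the positivity of the coefficients are contained in theorem \ref{kl}. The deformed algorithm stops when all the $F_t(Y_{i,a})$ are finite sums \cite[\S7.1.2]{H2}. These series have nonnegative coefficients, so they are finite if and only if they are finite at $t=1$. The structure constants are given by theorem \ref{prod}. Only dominant monomials occur there, by the first paragraph of the proof of proposition \ref{triang}.
\end{proof}

\subsection{Jordan blocks}

The operator $B$ is injective. Indeed, let $v\neq0$ be an integer vector, and choose $(j,b)$ in its support with $\hgt(b)+r_j$ maximal. By (R), the exponent of $Y_{j,bq_j}$ in $A^{-v}$ is $-v_{j,b}\neq0$. So the summands in theorem \ref{weights} are exactly the generalized eigenspaces of the Cartan subalgebra, which is generated by the $\phi^\pm_{i,k}$.

\begin{thm}\label{jordan}
Let $m$ be dominant. The coefficient of $m\tA^{-v}$ in $L_t(m)$ has the form $\sum_{k\geq1}\gamma_k[k]$ with $\gamma_k\in\NN$. A generic element of the image of the Cartan subalgebra acts on the generalized eigenspace $mA^{-v}$ of $L(m)$ with exactly $\gamma_k$ Jordan blocks of size $k$.
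\end{thm}

\begin{proof}
The eigenspace is $H=H(g(m),v)$. The class $\eta=\sum_k\xi_k$ is relatively ample for $\pi$. By the relative hard Lefschetz theorem \cite{BBD}, $\eta^k:H^{-k}\to H^k$ is bijective for all $k\geq0$. This gives the first claim, and shows that $\eta$ has $\gamma_k$ blocks of size $k$.

We show that $\eta$ lies in the image $\mathcal T$ of the Cartan subalgebra. For $n\geq1$ put $p_n(y)=\sum_{k:x_k=y}(e^{\xi_k}-1)^n$. By theorem \ref{weights}, the logarithmic derivative of $\phi_i^+(z)$ on $H$ is a rational function with values in $\mathcal T$. For $x=(i,a)$, its coefficient of $(z-a)^{-n-1}$ is
$$a^n\sum_y(n_{yx}-n_{xy})\,p_n(y).$$
Since $B$ is injective, all the $p_n(y)$ lie in $\mathcal T$. So does $\eta=\sum_{y,n}(-1)^{n-1}p_n(y)/n$.

Every element of $\mathcal T$ is a scalar plus an operator $\nu$ with $\nu H^{\geq l}\subset H^{\geq l+2}$ for all $l$. So $\nu^kH^{>-k}\subset H^{>k}$, and
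$$\mathrm{rank}(\nu^k)\leq\dim H^{\leq-k}+\dim H^{>k}=\mathrm{rank}(\eta^k).$$
Thus $\eta$ maximizes the ranks of all the powers, and its Jordan type is the generic one.
\end{proof}

\section*{Notations}

\begin{tabular}{lll}
$\zeta_{ij}$, $\rho_{ij}$, $l_e$, $d_e$ & structure functions and parameters & section \ref{back}\\
$L(\psi)$, $Y_{i,a}$, $A_x$, $\Psi_x$ & simple module and $\ell$-weights & section \ref{hw}\\
$\Gamma$, $n_{xy}$, $B$, $g(\psi)$ & quiver and associated data & section \ref{back}\\
$\tA^{-v}$, $\Lambda$, $*$ & $t$-deformed algebra & section \ref{torus}\\
$\Kf_t$, $F_t$, $E_t$, $L_t$, $P_{M,v}$ & objects of \cite{H2} & section \ref{reminder}\\
$\Mf$, $\Mf_0$, $\Lf$, $\Fl_\bx$ & moduli spaces & section \ref{geom}\\
$[K:\delta]$, $H(g,v)$, $h_{g,v}$, $G_t$ & skyscraper multiplicities & section \ref{geom}\\
$\Mf^J$, $\mathcal S_u$, $\Nf$, $\varsigma$ & strata and direct sums & section \ref{formulas}\\
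$\EE$, $\omega_v$ & data of the recursion & section \ref{roots}
\end{tabular}

\end{document}
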